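\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\OL}{\mathcal{OL}_\infty}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\C}{\mathbb{C}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}

\title{A sharp gap for $\mathcal{OL}_\infty$ and strong NF algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $c=1.2607\ldots$ be the real root of $c^3+7c^2+11c-27$. We show that every $C^*$-algebra $A$ with $\OL(A)<c$ is a strong NF algebra, and that $c$ cannot be increased. In particular, $\OL(A)=1$ if and only if $A$ is strong NF, which answers a question of Junge, Ozawa and Ruan. We also show that every nuclear $C^*$-algebra has $\OL(A)\leq(1+\sqrt5)/2$. This is again optimal, and it confirms their conjectured bound of $2$. As an application, we compute $\OL$ for separable simple $C^*$-algebras.
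\end{abstract}
\maketitle

\section{Introduction}
The purpose of this paper is to determine exactly how small the invariant $\OL$ must be to force a $C^*$-algebra to be strong NF, and exactly how large it can be on nuclear $C^*$-algebras.

A $C^*$-algebra $A$ is \emph{strong NF} if each finite subset of $A$ lies arbitrarily close to the range of a completely positive complete isometry from a finite dimensional $C^*$-algebra into $A$. These algebras were introduced by Blackadar and Kirchberg \cite{BK97,BK01}. They proved that a separable $C^*$-algebra is strong NF if and only if it is nuclear and has a separating family of quasidiagonal irreducible representations \cite[Corollary 1.3]{BK07}.

Following Junge, Ozawa and Ruan \cite{JOR}, let $\OL(A)$ be the infimum of those $\lambda$ for which each finite subset of $A$ lies in the range of an injective linear map $\phi:B\to A$, with $B$ a finite dimensional $C^*$-algebra and $\|\phi\|_{cb}\|\phi^{-1}\|_{cb}<\lambda$. This number is finite exactly when $A$ is nuclear, and it equals $1$ when $A$ is strong NF. The converse of the last statement was asked in \cite[Section 6]{JOR}.

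\begin{question}\label{q:JOR}
Does $\OL(A)=1$ imply that $A$ is strong NF?
\end{question}

For unital $A$, it was shown in \cite{JOR} that $\OL(A)=1$ implies quasidiagonality, and that $A$ is strong NF if it can be approximated by ranges of exact complete isometries. Eckhardt \cite{Eck08} showed that a separable unital $A$ with $\OL(A)<1.005$ has a separating family of stably finite irreducible representations. The closest earlier result is the main theorem of \cite{Eck09}, which answers Question \ref{q:JOR} affirmatively when $A$ has a finite separating family of primitive ideals. We remove the assumption on the primitive ideals, and we replace the hypothesis $\OL(A)=1$ by the best possible inequality. Throughout, $c$ is the real root of $c^3+7c^2+11c-27$, so that
\begin{equation}\label{eq:c}
(c+3)^3(c-1)=16c,\qquad 1.26<c<1.261,
\end{equation}
and $\gamma=(1+\sqrt5)/2$.

\begin{theorem}\label{thm:main}
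Every $C^*$-algebra $A$ with $\OL(A)<c$ is a strong NF algebra.
\end{theorem}

In the other direction, it was shown in \cite{JOR} that $\OL(A)\leq6$ for nuclear $A$, and it was conjectured there that $6$ can be replaced by $2$. The bound was lowered to $3$ by Junge, Nielsen, Ruan and Xu \cite{JNRX}. Our second theorem gives the optimal bound, and also shows that Theorem \ref{thm:main} is sharp.

\begin{theorem}\label{thm:values}
Let $A$ be a nuclear $C^*$-algebra.
\begin{enumerate}
\item $\OL(A)\leq\gamma$.
\item If $A$ has no nonzero unital quotient, then $\OL(A)\leq c$.
\item If $A$ is unital and has no tracial state, then $\OL(A)=\gamma$.
\end{enumerate}
\end{theorem}

Thus $\OL$ takes its values in $\{1\}\cup[c,\gamma]\cup\{\infty\}$, and for the Cuntz algebra $\mathcal{O}_2$ we have
\[
\OL(\mathcal{O}_2\otimes K(\ell^2))=c,\qquad \OL(\mathcal{O}_2)=\gamma.
\]
As far as we know, these are the first exact values of $\OL$ other than $1$ and $\infty$. We do not know whether any value strictly between $c$ and $\gamma$ occurs.

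The proof in \cite{Eck09} perturbs $\phi$ to a complete order embedding, and an example there shows that this is not always possible. We work instead with singular values of $\phi^{-1}$. In Section \ref{sec:frames} we show that when $\OL(A)<c$, certain of these singular values avoid a fixed interval. Averaging turns this gap into approximate matrix representations of $A$, which can be localized in any given ideal. The use of Haagerup's approximate diagonals for such averaging follows \cite{CSSWW}. In Section \ref{sec:NF} we localize at a generic primitive ideal and prove Theorem \ref{thm:main}. Baire category in $\Prim(A)$ was applied to $\OL$ in \cite{Eck08}, and the division into irreducible representations with and without compact operators is as in \cite{Eck09}. Theorem \ref{thm:values} is proved in Section \ref{sec:behavior}.

We abbreviate completely positive contraction to CPC and unital completely positive to UCP. Ideals are closed, and $I^\perp$ is the annihilator of an ideal $I$. Matrix amplifications of a map are denoted by the same symbol as the map. We write $\eta\xi^*$ for the operator $\la\,\cdot\,,\xi\ra\eta$, and $s_1(T)\geq s_2(T)\geq\cdots$ for the singular values of $T$. A positive contraction $e\in A$ is called \emph{abelian} if $\sigma(e)$ has rank at most one for every irreducible representation $\sigma$.

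\section{Frames}\label{sec:frames}
We first collect some standard tools. We then prove three estimates on singular values and use them to build approximate representations.

\subsection{Preliminaries}
\begin{defn}
A \emph{$\lambda$-frame} for $A$ consists of a finite dimensional $C^*$-algebra $B=\bigoplus_kM_{n_k}$ and linear maps $\phi:B\to A$, $\psi:A\to B$ with
\[
\|\phi\|_{cb}\leq\lambda,\qquad\|\psi\|_{cb}\leq1,\qquad\psi\phi=\id_B.
\]
Its \emph{range} is $\phi(B)$. The coordinate maps of $\psi$ are denoted by $\psi_k:A\to M_{n_k}$.
\end{defn}

By Wittstock's extension theorem, if $\OL(A)<\lambda$ then every finite subset of $A$ lies in the range of a $\lambda$-frame. For $a$ in the range we have $\phi\psi(a)=a$, and hence $\|\psi(a)\|\geq\|a\|/\lambda$. Amplifying a $\lambda$-frame for $A$ gives a $\lambda$-frame for $M_r(A)$.

Every complete contraction from a $C^*$-algebra into $B(H)$ has the form $V^*\pi(\cdot)W$, with $\pi$ a representation and $V,W$ contractions. If the domain is unital, one can take $\pi$ unital and $V,W$ isometric. We also use Smith's lemma, which says that $\|\alpha\|_{cb}=\|\id_{M_N}\otimes\alpha\|$ for maps $\alpha$ into $M_N$. See \cite[Chapter 8]{Paulsen} for these facts.

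As in \cite{JOR}, upper bounds can be checked in the bidual.

\begin{lemma}\label{lem:criterion}
Let $A$ be nuclear. Suppose that for every finite dimensional $E\subset A$ and $\epsilon>0$ there is a $(\lambda+\epsilon)$-frame $(B,\phi,\psi)$ for $A^{**}$, with $\psi$ normal and $\|\phi\psi(x)-x\|\leq\epsilon\|x\|$ for $x\in E$. Then $\OL(A)\leq\lambda$. Nuclearity need not be assumed if the maps $\phi$ take values in $A$.
\end{lemma}
\begin{proof}
Fix a basis $(x_j)$ of $E$ consisting of unit vectors, with biorthogonal functionals $f_j\in A^*$. Nuclear $C^*$-algebras are locally reflexive \cite[Chapter 9]{BO}, so $\phi$ is a point-weak* limit of maps $B\to A$ of cb-norm at most $\lambda+\epsilon$. By the Hahn--Banach theorem, some convex combination $\phi'$ of these satisfies $\|\psi\phi'-\id_B\|_{cb}\leq\epsilon$ and $\|\phi'\psi(x_j)-x_j\|\leq2\epsilon$ for all $j$. Put
\[
S=\id_A+\sum_jf_j(\cdot)\big(\phi'\psi(x_j)-x_j\big).
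\]
Then $\|S-\id_A\|_{cb}\leq2\epsilon\sum_j\|f_j\|$ and $S(E)\subset\phi'(B)$. For small $\epsilon$, the range of $S^{-1}\phi'$ contains $E$, and $(\psi\phi')^{-1}\psi S$ is a left inverse of $S^{-1}\phi'$. Let $\epsilon\to0$.
\end{proof}

For a column $a=(a_j)\in M_{r,1}(A)$, a representation $(\pi,H)$ and $T\in B(H)$, set
\[
\Phi_a(T)=\sum_j\pi(a_j)^*T\pi(a_j).
\]

\begin{lemma}\label{lem:column}
Let $A$ be nuclear, $F\subset A$ finite and $\epsilon>0$. There is a contraction $a\in M_{r,1}(A)$ such that, for all $x\in F$ and all $\pi$ and $T$,
\[
\|a^*ax-x\|\leq\epsilon,\qquad\|[\pi(x),\Phi_a(T)]\|\leq\epsilon\|T\|.
\]
If $A$ is unital, we can take $a^*a=1$.
\end{lemma}
\begin{proof}
A unital nuclear $C^*$-algebra has an approximate diagonal in the convex hull of $\{z^*\otimes z:\|z\|\leq1\}$ (\cite[Theorem 3.1]{Haagerup}; see \cite[Lemma 3.1]{CSSWW}). Write a suitable member as $\sum_ja_j^*\otimes a_j$, and replace $a$ by $a(a^*a)^{-1/2}$. If $A$ is not unital, apply this to the unitization and multiply $a$ on the right by a suitable member of an approximate unit of $A$.
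\end{proof}

\subsection{Singular values}
The constant $c$ comes from the function
\[
\Delta_\lambda(t,y)=\lambda-1-(1-y^2)\Big(\frac{t}{\lambda-y}-\frac{t^2}{1-ty}\Big),
\qquad \lambda>1,\quad 0\leq t<1,\quad|y|\leq1.
\]

\begin{lemma}\label{lem:calculus}
We have $\Delta_c\geq0$. There are $t_0\in(4/9,1/2)$ and $y_0\in(0,3/4)$ such that $\Delta_\lambda(t_0,y_0)<0$ whenever $1<\lambda<c$.
\end{lemma}
\begin{proof}
Write $y=c(1-v^2)$ with $v>0$, and put $m=c(1+v)$. Direct expansion gives
\[
\frac{t}{c-y}-\frac{t^2}{1-ty}=\frac1{m^2v^2}\Big(1-\frac{(1-mt)^2}{1-ty}\Big).
\]
Hence
\[
\Delta_c(t,y)\geq\frac{c^2p(v)-1}{m^2v^2},\qquad\text{where }p(v)=(1+v)^2(cv^2-2v+1),
\]
with equality if $mt=1$. Since $p'(v)=2v(1+v)(2cv+c-3)$, the minimum of $p$ on $(0,\infty)$ is at $v_0=(3-c)/2c$. By \eqref{eq:c},
\[
c^2p(v_0)=\frac{(c+3)^3(c-1)}{16c}=1.
\]
So $\Delta_c\geq0$, with equality at $t_0=2/(3+c)\approx0.469$ and $y_0=c(1-v_0^2)\approx0.661$. Finally, $\Delta_\lambda$ is strictly increasing in $\lambda$.
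\end{proof}

\begin{lemma}\label{lem:gap}
Let $1<\lambda<c$. There are $4/9<t_1<t_2<1/2$ and $\delta>0$ with the following property. If $b$ is a positive contraction in the range of a $\lambda$-frame and $t\in[t_1,t_2]$, then for no $k$ are there unit vectors $\xi,\eta\in\C^{n_k}$ with
\[
\|\psi_k(b)\xi-t\eta\|\leq\delta,\qquad\|\psi_k(b)^*\eta-t\xi\|\leq\delta,\qquad\|\psi_k(b^5)\xi-t\eta\|\leq\delta.
\]
\end{lemma}
\begin{proof}
Put $y=y_0$, and choose an interval $[t_1,t_2]\subset(4/9,1/2)$ on which $\Delta_\lambda(\cdot,y)<0$. It suffices to show that the three inequalities imply $\Delta_\lambda(t,y)\geq-O(\delta)$, with an absolute implied constant.

Factor $\psi_k=V^*\pi(\cdot)W$ and $\pi\phi=\lambda V_1^*\theta(\cdot)W_1$, where $\theta$ is a representation of $B$ and $V,W,V_1,W_1$ are contractions. Write $\hat z=\left[\begin{smallmatrix}0&z\\z^*&0\end{smallmatrix}\right]$. Put $C=V_1\oplus W_1$ and $\zeta=(V\eta,W\xi)/\sqrt2$. Then $\mu=\la\theta(\cdot)C\zeta,C\zeta\ra$ is a positive functional on $M_2(B)$ of norm at most one. Since $\psi\phi=\id_B$,
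\begin{equation}\label{eq:mu}
\mu(\hat z)=\lambda^{-1}\re\la z_k\xi,\eta\ra\qquad(z\in B).
\end{equation}
Let $Z=\psi(\hat b)$. As $b$ is in the range of the frame, $C^*\theta(Z)C=\pi(\hat b)/\lambda$.

The function $f(s)=s^2/(1-ys)$ is operator convex on $[-1,1]$ and vanishes at $0$. Also $f(s/\lambda)\geq f(1/\lambda)s^5$ on $[-1,1]$, because $s^3(1-ys/\lambda)$ is increasing on $[0,1]$. Jensen's operator inequality \cite{HP} now gives
\begin{equation}\label{eq:lower}
\mu(f(Z))\geq\la f(\pi(\hat b)/\lambda)\zeta,\zeta\ra\geq f(1/\lambda)\re\la\psi_k(b^5)\xi,\eta\ra\geq\frac{t-\delta}{\lambda(\lambda-y)}.
\end{equation}

For an upper estimate, write
\[
f(s)=\frac{1+ys}{1-y^2}-g(s),\qquad g(s)=\frac{1-s^2}{(1-y^2)(1-ys)}\geq0.
\]
Let $\Pi\in M_2(M_{n_k})$ be the projection onto $\zeta_0=(\eta,\xi)/\sqrt2$. We have $\|Z\zeta_0-t\zeta_0\|\leq\delta$ and $g$ is Lipschitz, so $\|g(Z)\zeta_0-g(t)\zeta_0\|=O(\delta)$. Since $g(Z)\geq0$, it follows that $g(Z)\geq g(t)\Pi-O(\delta)$. Moreover $\Pi\geq\widehat{\eta\xi^*}$, so $\mu(\Pi)\geq1/\lambda$ by \eqref{eq:mu}. Therefore
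\[
\mu(f(Z))\leq\frac{1+yt/\lambda}{1-y^2}-\frac{g(t)}\lambda+O(\delta)=\frac1\lambda\Big(\frac{\lambda-1}{1-y^2}+f(t)\Big)+O(\delta).
\]
Together with \eqref{eq:lower}, this says that $\Delta_\lambda(t,y)\geq-O(\delta)$.
\end{proof}

The next two lemmas limit what a single summand of $B$ can see above the gap.

\begin{lemma}\label{lem:orth}
Let $a_1,a_2$ be contractions in the range of a $\lambda$-frame with $\lambda<4/3$. Suppose every irreducible representation of $A$ annihilates $a_1$ or $a_2$. Then $\min_j\|\psi_k(a_j)\|<4/9$ for each $k$.
\end{lemma}
\begin{proof}
Suppose not. After scaling down the $a_j$, both norms equal $t=4/9$. Choose unit vectors with $\psi_k(a_j)\xi_j=t\eta_j$, so that also $\psi_k(a_j)^*\eta_j=t\xi_j$. Put $s=\sqrt{1-t^2}$ and
\[
z=s\begin{bmatrix}0&\eta_1\xi_2^*\\ \eta_2\xi_1^*&0\end{bmatrix}\in M_2(B).
\]
Each of $z\pm\diag(\psi(a_1),-\psi(a_2))$ is a contraction. Indeed, it maps $\C\xi_1\oplus\C\xi_2$ to $\C\eta_1\oplus\C\eta_2$ by the unitary matrix $\left[\begin{smallmatrix}\pm t&s\\s&\mp t\end{smallmatrix}\right]$, and it maps the orthogonal complement of the first space contractively into that of the second. Hence
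\[
\|\phi(z)\pm\diag(a_1,-a_2)\|\leq\lambda.
\]
In each irreducible representation, $\phi(z)+\diag(a_1,a_2)$ agrees with one of these two elements. So it too has norm at most $\lambda$. Applying $\psi$ and compressing gives
\[
\lambda\geq\left\|\begin{bmatrix}t&s\\s&t\end{bmatrix}\right\|=\frac{4+\sqrt{65}}9>\frac43.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:abelian}
Let $e$ be an abelian element in the range of a $\lambda$-frame with $\lambda<19/15$. Then $s_2(\psi_k(e))<4/9$ for each $k$.
\end{lemma}
\begin{proof}
Suppose not. Replacing $(\phi,\psi)$ by $(\phi(u\,\cdot),u^*\psi)$ for a unitary $u\in B$, we may assume $\psi(e)\geq0$. Then $\frac32\psi_k(e)$ has orthonormal eigenvectors $\xi_1,\xi_2$ with eigenvalues $d_1,d_2\in[2/3,3/2]$. Let $d$ be its restriction to their span, and let $q\in B\otimes M_2$ be the projection onto $\mathrm{span}\{\xi_1,\xi_2\}\otimes\C^2$. With $\varepsilon_1,\varepsilon_2$ the standard basis of $\C^2$, set
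\[
\alpha_j=\frac1{2-d_j}-\frac12,\qquad\kappa=\Big(1+\sum_j\frac1{2\alpha_j}\Big)^{-1},\qquad\Omega=\sum_j\sqrt{\kappa/\alpha_j}\;\xi_j\otimes\varepsilon_j.
\]
Recall that for positive invertible $T$, we have $\Omega\Omega^*\leq T$ if and only if $\la T^{-1}\Omega,\Omega\ra\leq1$. For each unit vector $x\in\C^2$,
\[
\la(2-d\otimes xx^*)^{-1}\Omega,\Omega\ra=\tfrac12\|\Omega\|^2+\kappa=1,
\]
and so
\begin{equation}\label{eq:small}
0\leq d\otimes xx^*+\Omega\Omega^*\leq2.
\end{equation}
On the other hand, let $M=34/15$. Then $d_j(M-d_j)\geq16/15$, and a computation gives
\[
\la(M-d\otimes1)^{-1}\Omega,\Omega\ra-1=\kappa\Big(1-\sum_j\frac{8/15}{d_j(M-d_j)}\Big)\geq0.
\]
Hence
\begin{equation}\label{eq:large}
\|d\otimes1+\Omega\Omega^*\|\geq34/15.
\end{equation}

Put $z=\Omega\Omega^*-q+\frac12d\otimes1\in q(B\otimes M_2)q$ and $m_x=\frac32xx^*-\frac34$. The element $z+\psi(e)\otimes m_x$ commutes with $q$. On $q$ it equals $d\otimes xx^*+\Omega\Omega^*-1$, and on $1-q$ it has norm at most $3/4$. By \eqref{eq:small} it is a contraction, so
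\[
\|\phi(z)+e\otimes m_x\|\leq\lambda\qquad\text{for every unit vector }x.
\]
Let $(\sigma,H)$ be irreducible and $h\in H\otimes\C^2$. Since $\sigma(e)$ has rank at most one, $(\sigma(e)\otimes1)h$ lies in $H\otimes\C x$ for some unit vector $x$. For this $x$ we have $(\sigma(e)\otimes m_x)h=\frac34(\sigma(e)\otimes1)h$. As $\sigma$ and $h$ were arbitrary, $\|\phi(z)+\frac34e\otimes1\|\leq\lambda$. Applying $\psi$ and cutting by $q$ gives $\|d\otimes1+\Omega\Omega^*-1\|\leq\lambda$. By \eqref{eq:large}, $\lambda\geq19/15$.
\end{proof}

Note that $c<19/15<4/3$, so all three lemmas apply to $\lambda$-frames with $1<\lambda<c$.

\subsection{Approximate representations}
\begin{proposition}\label{prop:local}
Let $\OL(A)<c$ and let $I$ be a nonzero ideal of $A$. There are CPCs $\rho_i$ from $A$ into matrix algebras and an ultrafilter $\omega$ on the index set such that:
\begin{enumerate}
\item $\lim_\omega\|\rho_i(xy)-\rho_i(x)\rho_i(y)\|=0$ for all $x,y\in A$;
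\item $\lim_\omega\|\rho_i(e)\|>0$ for some $e\in I$;
\item $\lim_\omega\|\rho_i(x)\|=0$ for all $x\in I^\perp$;
\item $\lim_\omega s_2(\rho_i(x))=0$ for all abelian $x\in A$.
\end{enumerate}
\end{proposition}
\begin{proof}
Fix $\OL(A)<\lambda<c$, take $t_1,t_2$ from Lemma \ref{lem:gap}, and fix a positive $e\in I$ of norm one. The indices are the pairs $i=(F,\epsilon)$ with $e\in F\subset A$ finite and $\epsilon>0$, directed in the usual way. Let $\omega$ be an ultrafilter containing all tails. For each $i$ choose, in this order:
\begin{itemize}
\item a column $a\in M_{r,1}(A)$ as in Lemma \ref{lem:column};
\item a $\lambda$-frame whose range contains the entries of $aa^*$ and of $axa^*$ for $x\in F$;
\item an index $k$ with $\|\psi_k(aea^*)\|=\|\psi(aea^*)\|$;
\item a factorization $\psi_k=V^*\pi(\cdot)W$, with $\pi$ acting on $H$ and $V,W$ contractions.
\end{itemize}
We mostly suppress $i$, and write $\approx$ when a difference tends to zero along $\omega$. Since $\|aea^*\|\approx1$,
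\begin{equation}\label{eq:bige}
\lim_\omega\|\psi_k(aea^*)\|\geq1/\lambda.
\end{equation}

Define contractions $X=\pi(a)^*(1_r\otimes W)$ and $Y=\pi(a)^*(1_r\otimes V)$, and put
\[
R=XX^*=\Phi_a(WW^*),\qquad L=YY^*=\Phi_a(VV^*),\qquad T=L^{1/2}RL^{1/2}.
\]
These three operators are positive contractions of finite rank, and they asymptotically commute with $\pi(x)$ for each $x\in A$. We have $\psi_k(axa^*)=Y^*\pi(x)X$, and this operator has the same nonzero singular values as $L^{1/2}\pi(x)R^{1/2}$. Thus for positive $x$ and each $j$,
\begin{equation}\label{eq:sing}
s_j(\psi_k(axa^*))^2\approx s_j(\pi(x)T\pi(x)).
\end{equation}
For a positive contraction $x$, let $\Sigma_x\subset[0,1]^2$ be the joint spectrum of the commuting elements $\pi(x)$ and $T$ of the ultraproduct $\prod_\omega B(H)$.

We claim that $\Sigma_x$ contains no point $(\tau,t^2)$ with $\tau>0$ and $t\in[t_1,t_2]$. Otherwise there are unit vectors $v\in H$ with $\pi(x)v\approx\tau v$ and $Tv\approx t^2v$. Put $w=RL^{1/2}v$. Then
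\[
L^{1/2}w\approx t^2v,\qquad RLw\approx t^2w,\qquad\pi(x)w\approx\tau w.
\]
Since $a^*ax\approx x$ and $\tau>0$, we also have $\pi(a^*a)w\approx w$. Let $b=aa^*$, so that $\psi_k(b)=Y^*X$, and set
\[
\eta=t^{-2}Y^*w,\qquad\xi=t^{-1}\psi_k(b)^*\eta.
\]
Then $\|\eta\|\approx1$ and $X\xi=t^{-3}RLw\approx t^{-1}w$. It follows that $\psi_k(b)\xi\approx t\eta$, that $\|\xi\|^2=t^{-1}\la\eta,\psi_k(b)\xi\ra\approx1$, and that
\[
\psi_k(b^5)\xi=Y^*\pi(a^*a)^4X\xi\approx t\eta.
\]
This contradicts Lemma \ref{lem:gap} for the amplified frames, and proves the claim.

Let $\chi:[0,1]\to[0,1]$ be continuous, equal to $0$ on $[0,t_1^2]$ and to $1$ on $[t_2^2,1]$. Define
\[
\rho_i(x)=\chi(T)^{1/2}\pi(x)\chi(T)^{1/2},
\]
acting on the finite dimensional range of $T$. By the claim, $\pi(x)(\chi(T)-\chi(T)^2)\approx0$ for positive contractions $x$, and hence for all $x\in A$. This gives (1). By \eqref{eq:bige} and \eqref{eq:sing}, $\Sigma_e$ contains a point $(\tau,s)$ with $\tau^2s\geq\lambda^{-2}>t_2^2$. Then $\tau\chi(s)>0$, which gives (2).

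Now let $x$ be a positive contraction and $j\in\{1,2\}$, and suppose $\lim_\omega s_j(\rho_i(x))>\beta>0$. Choose continuous $f,g:[0,1]\to[0,1]$ such that $f(0)=0$, $f=1$ on $[\beta/2,1]$, $g=0$ on $[0,\beta/2]$ and $g=1$ on $[\beta,1]$. Then $f(\tau)^2s\geq t_1^2\,g(\tau\chi(s))$ on $[0,1]^2$. So in the ultraproduct, $\pi(f(x))T\pi(f(x))$ dominates $t_1^2$ times the class of $(g(\rho_i(x)))_i$. By \eqref{eq:sing},
\[
\lim_\omega s_j\big(\psi_k(af(x)a^*)\big)\geq t_1>4/9.
\]
If $j=1$ and $x\in I^\perp$, this and \eqref{eq:bige} contradict Lemma \ref{lem:orth}, applied to $aea^*$ and $af(x)a^*$. If $j=2$ and $x$ is abelian, it contradicts Lemma \ref{lem:abelian}, since $af(x)a^*$ is abelian in $M_r(A)$. This proves (3) and (4).
\end{proof}

\section{Strong NF algebras}\label{sec:NF}
A representation $(\sigma,H)$ is quasidiagonal if there are finite rank projections which almost commute with any given finite subset of $\sigma(A)$ and almost fix any given finite subset of $H$. We will show that a generic irreducible representation has this property.

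\subsection{Technical lemmas}
Part (1) of the first lemma is Dixmier's classical observation on separated points of $\Prim(A)$.

\begin{lemma}\label{lem:generic}
Let $A$ be separable. The ideals $J\in\Prim(A)$ with the following properties form a dense set.
\begin{enumerate}
\item If $b\in A$ and $\|b+J\|<r$, then $\|b+J'\|\leq r$ for all $J'$ in a neighborhood of $J$.
\item If $(\sigma,H)$ is irreducible with kernel $J$ and $K(H)\subset\sigma(A)$, then $A$ has an abelian element outside $J$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $A_0\subset A$ be countable and dense. For $a=(|b|-r)_+$, with $b\in A_0$ and $r>0$ rational, consider the open sets
\[
N_a=\{J:a\notin J\},\qquad O_a=\{J:[axa,aya]\notin J\text{ for some }x,y\in A\}.
\]
For irreducible $\sigma$, we have $\ker\sigma\notin O_a$ exactly when $\sigma(a)$ has rank at most one. The boundaries of these countably many open sets are nowhere dense, and $\Prim(A)$ is a Baire space \cite[Theorem 4.3.5]{Pedersen}. So the ideals lying in none of the boundaries are dense. Let $J$ be one of them.

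If $b\in A_0$ and $r>\|b+J\|$ is rational, then $J\notin N_a$, so a neighborhood of $J$ misses $N_a$. This gives (1) for such $b$ and $r$, and the general case follows by approximation.

For (2), choose $b\in A_0$ with $\sigma(b)$ at distance less than $1/2$ from a rank one projection, and put $a=(|b|-1/2)_+$. Then $\sigma(a)$ has rank one, so an open neighborhood of $J$ misses $O_a$. Let $I$ be the corresponding ideal. Since $\sigma(I)\supset K(H)$, there is a positive $h\in I$ with $\sigma(aha)\neq0$. After normalization, $aha$ is abelian.
\end{proof}

\begin{lemma}\label{lem:GCR}
Let $K(H)\subset D\subset B(H)$ with $D$ a separable nuclear $C^*$-algebra. Let $\theta_n:D\to M_{d_n}$ be asymptotically multiplicative CPCs. Suppose that $\|\theta_n(p)\|\to1$ and $s_2(\theta_n(p))\to0$ for some rank one projection $p$. Then the identity representation of $D$ is quasidiagonal.
\end{lemma}
\begin{proof}
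We may assume that $\dim H=\infty$. After adjoining $1$ to $D$, or else cutting down and normalizing $\theta_n$, we may assume that $1\in D$ and that $\theta_n$ is unital. All rank one projections are equivalent in $D$. So for each finite rank projection $N$, the restriction of $\theta_n$ to $NDN$ is asymptotically equal to a *-homomorphism of multiplicity one. That is, $\theta_n(z)-Z_n^*zZ_n\to0$ for $z\in NDN$, where $Z_n:\C^{d_n}\to H$ and $Z_nZ_n^*=N$.

Let $F\subset D$ be finite and $\epsilon>0$. We claim that for all large $n$ there is $V:\C^{d_n}\to H$ with
\begin{equation}\label{eq:compress}
\|V^*xV-\theta_n(x)\|<3\epsilon\qquad(x\in F).
\end{equation}
Let $\Lambda:D\to D$ be the quotient map onto $D/K(H)$ followed by a UCP lifting, which exists by the Choi--Effros theorem. Then $x-\Lambda(x)$ is compact for $x\in D$. A quasicentral approximate unit provides a finite rank positive contraction $u$ with
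\[
\|x-u^{1/2}xu^{1/2}-(1-u)^{1/2}\Lambda(x)(1-u)^{1/2}\|<\epsilon\qquad(x\in F).
\]
Let $N$ be the support of $u$. By Stinespring's theorem,
\[
\theta_n\big((1-u)^{1/2}\Lambda(x)(1-u)^{1/2}\big)=V_n^*\pi_n(x)V_n,
\]
where $\pi_n$ is a unital representation on a separable space that annihilates $K(H)$. So for large $n$ and $x\in F$, the operator $\theta_n(x)$ is within $2\epsilon$ of the compression of $x\oplus\pi_n(x)$ by the column $(u^{1/2}Z_n,V_n)$. By Voiculescu's theorem \cite[Section 1.7]{BO}, $\id\oplus\pi_n$ is approximately unitarily equivalent to $\id$. This proves \eqref{eq:compress}.

Now let $F$ contain $1$, a given finite rank projection $N_0$, and $x$, $x^*x$, $xx^*$ for $x$ in a given finite set. After a small perturbation, $V$ is an isometry. Put $Q=VV^*$. Since
\[
\|(1-Q)xQ\|^2=\|V^*x^*xV-(V^*xV)^*(V^*xV)\|,
\]
and likewise for $x^*$, the projection $Q$ almost commutes with the given set. Also $V^*N_0V$ is close to a projection of the same rank as $N_0$. Hence $N_0QN_0$ is close to $N_0$, so $Q$ almost fixes the range of $N_0$.
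\end{proof}

\subsection{The main theorem}
\begin{proof}[Proof of Theorem \ref{thm:main}]
The algebra $A$ is nuclear. Suppose first that it is separable. Let $J$ be as in Lemma \ref{lem:generic}, and let $(\sigma,H)$ be irreducible with kernel $J$. A dense set of primitive ideals has zero intersection. So by \cite[Corollary 1.3]{BK07} it suffices to prove that $\sigma$ is quasidiagonal.

Let $(U_n)$ be a decreasing base of open neighborhoods of $J$, and let $I_n$ be the corresponding ideals. Proposition \ref{prop:local}, applied to $I_n$, gives a *-homomorphism $\rho^{(n)}$ from $A$ into an ultraproduct of matrix algebras which is nonzero on $I_n$ and vanishes on $I_n^\perp$. We claim that
\[
\|\rho^{(n)}(b)\|\to\|\sigma(b)\|\qquad(b\in A).
\]
If $0<r<\|\sigma(b)\|$, then $\{J':\|b+J'\|>r\}$ is an open neighborhood of $J$. So for large $n$, the ideal generated by $(|b|-r)_+$ contains $I_n$, and therefore $\|\rho^{(n)}(b)\|>r$. If $r>\|\sigma(b)\|$, then Lemma \ref{lem:generic}(1) shows that $(|b|-r)_+\in I_n^\perp$ for large $n$, and therefore $\|\rho^{(n)}(b)\|\leq r$. This proves the claim.

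If $K(H)\subset\sigma(A)$, fix an abelian element $e\notin J$. Since $A$ is separable, we can select one coordinate map $\rho_n$ of each $\rho^{(n)}$ so that the sequence $(\rho_n)$ is asymptotically multiplicative, $\|\rho_n(b)\|\to\|\sigma(b)\|$ for all $b\in A$, and $s_2(\rho_n(e))\to0$ when $e$ is defined. Compose $\rho_n$ with a CPC lifting $\sigma(A)\to A$ to obtain $\theta_n$. As $\rho_n\to0$ on $J$, we have $\theta_n\sigma-\rho_n\to0$ pointwise. So the $\theta_n$ are asymptotically multiplicative and asymptotically isometric, and $\sigma(A)$ is a quasidiagonal $C^*$-algebra.

If $\sigma(A)\cap K(H)=\{0\}$, then $\sigma$ is quasidiagonal, because every faithful essential representation of a separable quasidiagonal $C^*$-algebra is quasidiagonal \cite[Section 7.2]{BO}. Otherwise $K(H)\subset\sigma(A)$, and Lemma \ref{lem:GCR} applies with $p=\sigma(e)/\|\sigma(e)\|$.

For general $A$, fix $\OL(A)<\lambda<c$ and a finite set $F\subset A$. Let $A_1=C^*(F)$. Given a separable $A_n$, choose a countable dense subset of it and, for each finite part of that subset, a $\lambda$-frame whose range contains it. Let $A_{n+1}$ be generated by the ranges of these frames. The closure $A_\infty$ of $\bigcup_nA_n$ is separable, and $\OL(A_\infty)\leq\lambda$ by Lemma \ref{lem:criterion}. So $A_\infty$ is strong NF. Since it contains $F$, and $F$ was arbitrary, $A$ is strong NF.
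\end{proof}

\section{Behavior of $\OL$}\label{sec:behavior}
\subsection{Upper bounds}
If $(\sigma_j,H_j)$ are finitely many pairwise inequivalent irreducible representations of $A$, we regard $M=\bigoplus_jB(H_j)$ as a direct summand of $A^{**}$.

\begin{lemma}\label{lem:beta}
Let $A$ be nuclear, $E\subset A$ finite dimensional and $\epsilon>0$. There are a summand $M$ as above, a finite rank projection $P\in M$ and a map $\beta:PMP\to A$ such that $\|\beta\|_{cb}\leq1+\epsilon$ and $\beta(PxP)=x$ for $x\in E$.
\end{lemma}
\begin{proof}
By nuclearity, and a perturbation as in Lemma \ref{lem:criterion}, there are a complete contraction $\alpha:A\to M_N$ and a map $\alpha':M_N\to A$ with $\alpha'\alpha=\id$ on $E$ and $\|\alpha'\|_{cb}\leq\sqrt{1+\epsilon}$. The unit sphere of $M_N(E)$ is compact. So we can choose $M$ and $P$ such that compression by $P$ reduces norms on $M_N(E)$ by a factor of at most $\sqrt{1+\epsilon}$. By Smith's lemma, the map $PxP\mapsto\alpha(x)$ on $PEP$ has cb-norm at most $\sqrt{1+\epsilon}$. Extend it to $PMP$ by Wittstock's theorem and compose with $\alpha'$.
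\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:values}(1)]
Given $E$ and $\epsilon$, take $M$, $P$ and $\beta$ from Lemma \ref{lem:beta}, and let $E'\supset E$ be the range of $\beta$. Enlarging $P$, we may assume that it is the identity on each finite dimensional $H_j$. Choose a finite rank projection $Q\geq P$ in $M$ with $Px=PxQ$ for all $x\in E$. Next choose a projection $P'\in M$, orthogonal to $P$, such that $P'E'Q=0$ and $P+P'$ has the same rank as $Q$ in each $H_j$. This is possible because only finitely many dimensions must be avoided, and $Q=P$ on each finite dimensional $H_j$.

The space $B=(P+P')MQ$ is completely isometric to a finite dimensional $C^*$-algebra. Define $\psi:A^{**}\to B$ and $\phi:B\to A^{**}$ by
\[
\psi(a)=(P+P')aQ,\qquad\phi(b)=b+(1-P)\beta(PbP).
\]
Since $P'E'Q=0$, we have $\psi\phi=\id_B$. For $x\in E$ we have $\psi(x)=Px$, and so $\phi\psi(x)=x$.

Let $b$ be a contraction in $B$ and put $y=\beta(PbP)$. Represent $A^{**}$ faithfully, and write a vector as $\xi=\xi_1+\xi_2$ with $\xi_1=Q\xi$. Then
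\[
\la b\xi,(1-P)y\xi\ra=\la b\xi_1,P'y\xi\ra=\la b\xi_1,P'y\xi_2\ra.
\]
Therefore
\[
\|\phi(b)\xi\|^2\leq(1+\epsilon)^2\big(2\|\xi_1\|^2+2\|\xi_1\|\|\xi_2\|+\|\xi_2\|^2\big)\leq(1+\epsilon)^2\gamma^2\|\xi\|^2,
\]
because the largest eigenvalue of $\left[\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right]$ is $\gamma^2$. The same calculation applies to matrices over $B$. Now use Lemma \ref{lem:criterion}.
\end{proof}

For part (2) we replace the sharp cut $P$ by a gradual one. The required profile exists because $\Delta_c\geq0$. Let $D=\diag(1,0)\in M_2$.

\begin{lemma}\label{lem:profile}
There is a continuous function $u=(u_1,u_2)^T:[0,1]\to\mathbb{R}^2$ such that, for all $t$,
\[
\sqrt t\,u_1(t)+\sqrt{1-t}\,u_2(t)=1,\qquad\pm\big(D-t\,u(t)u(t)^*\big)\leq c-u(t)u(t)^*.
\]
\end{lemma}
\begin{proof}
The two matrix inequalities say that $q_+(u)\leq1$ and $q_-(u)\leq1$, where
\[
q_\pm(u)=(1\mp t)\Big(\frac{u_1^2}{c\mp1}+\frac{u_2^2}c\Big).
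\]
The function $\max(q_+,q_-)$ is strictly convex and coercive. So it has a unique minimizer $u(t)$ on the line $\sqrt t\,u_1+\sqrt{1-t}\,u_2=1$, and $u(t)$ is continuous in $t$. We must show that the minimum is at most one. For $t=1$, take $u=(1,0)$. For $t<1$, the minimax theorem reduces this to the same assertion for each convex combination of $q_+$ and $q_-$. These combinations are the forms
\[
\frac{1-t^2}{1-ty}\Big(\frac{c-y}{c^2-1}u_1^2+\frac1cu_2^2\Big),\qquad-1\leq y\leq1.
\]
The minimum of $\alpha_1u_1^2+\alpha_2u_2^2$ on the line is $(t/\alpha_1+(1-t)/\alpha_2)^{-1}$. So we need
\[
\frac{t(c^2-1)}{c-y}+(1-t)c-\frac{1-t^2}{1-ty}\geq0.
\]
The left side equals $\Delta_c(t,y)$, so Lemma \ref{lem:calculus} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:values}(2)]
Given $E$ and $\epsilon$, take $M$, $P$ and $\beta$ from Lemma \ref{lem:beta}. Let $e$ belong to an approximate unit of $A$, and let $p_0\in A^{**}$ be its spectral projection for $[1/2,1]$. Then $1-p_0$ has infinite rank on each $H_j$. Otherwise either $H_j$ is finite dimensional or $\sigma_j(e)$ is invertible modulo the compact operators, and in both cases $A$ has a nonzero unital quotient. Put $p=p_0\vee P$, so that $1-p$ also has infinite rank on each $H_j$. For a suitable $e$ we have $\|x-pxp\|\leq\epsilon\|x\|$ for $x\in E$. Let $E'$ be the range of $p\beta(\cdot)p$.

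Using a quasicentral approximate unit, choose a finite rank positive contraction $h\in pMp$ with $hP=P$ which almost commutes with the unit ball of $E'$. The tolerance will be fixed below. Functions of $h$ are computed in $pA^{**}p$. Let $Q$ be the support of $h$, and choose $v\in M$ with $v^*v=Q$ and $pv=0$. With $u$ from Lemma \ref{lem:profile}, put
\[
S=\big(h^{1/2}+v(p-h)^{1/2}\big)Q,\qquad U=\big(u_1(h)+vu_2(h)\big)Q.
\]
Then $S^*S=S^*U=Q$, $SP=P$ and $\|U\|^2\leq c$. Let $B=QMQ$, and define
\[
\psi(a)=S^*aS,\qquad\phi(b)=U(b-\psi(y))U^*+y,\quad\text{where }y=p\beta(PbP)p.
\]
Since $S^*U=Q$, we have $\psi\phi=\id_B$. If $x\in E$ and $b=\psi(x)$, then $y=pxp$. Hence $\|\phi\psi(x)-x\|\leq(1+c)\epsilon\|x\|$.

It remains to estimate $\|\phi\|_{cb}$. The row $\iota=[\,p\ \ v\,]$ is a contraction, and $\psi(y)=h^{1/2}yh^{1/2}$. Thus
\[
\phi(b)=\iota\big[u(h)bu(h)^*+D\otimes y-u(h)h^{1/2}yh^{1/2}u(h)^*\big]\iota^*.
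\]
Define continuous matrix functions
\[
C(t)=c+\epsilon-u(t)u(t)^*,\qquad G(t)=C(t)^{-1/2}\big(D-t\,u(t)u(t)^*\big)C(t)^{-1/2}.
\]
By Lemma \ref{lem:profile}, $\|G(t)\|\leq1$. These functions and the finite dimensional space $E'$ do not depend on $h$. So if $h$ commutes well enough with $E'$, the expression in square brackets differs from
\[
u(h)bu(h)^*+C(h)^{1/2}\,G(h)(1_2\otimes y)\,C(h)^{1/2}
\]
by a linear function of $b$ of cb-norm at most $\epsilon$. The last displayed map has cb-norm at most $(c+\epsilon)(1+\epsilon)$, since $uu^*+C=c+\epsilon$. Now use Lemma \ref{lem:criterion}.
\end{proof}

\subsection{The unital lower bound}
\begin{theorem}\label{thm:unital}
If $A$ is unital and $\OL(A)<\gamma$, then there is a net of asymptotically multiplicative UCP maps from $A$ into nonzero matrix algebras.
\end{theorem}
\begin{proof}
Fix $\OL(A)<\lambda<\gamma$, so that $\kappa=(\lambda-1/\lambda)^{1/2}<1$. We first show that for every $\lambda$-frame and every unitary $u\in M_n(\phi(B))$,
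\begin{equation}\label{eq:invertible}
\psi_k(u)^*\psi_k(u)\geq1-\kappa^2.
\end{equation}
Let $t$ be the smallest singular value of $\psi_k(u)$, and assume $t<1$. As $\psi_k(u)$ is a square matrix, there are unit vectors with $\psi_k(u)\xi=t\eta$ and $\psi_k(u)^*\eta=t\xi$, even if $t=0$. Then $\psi(u)+(z-t)\eta\xi^*$ is a contraction for $|z|\leq1$. Put $w=\phi(\eta\xi^*)$, and note that $\|w\|\geq1$. The analytic function
\[
f(z)=1+\Big(\frac{z+t}{1+tz}-t\Big)u^*w
\]
is bounded by $\lambda$ on the unit disc. By von Neumann's inequality, $\lambda^{-1}(f-1)(1-\lambda^{-2}f)^{-1}$ takes contractive values, and it vanishes at $0$. So its derivative at $0$ is a contraction, which means that $(1-t^2)\|w\|\leq\lambda-1/\lambda$. This proves \eqref{eq:invertible}.

Given a finite set $F\subset A$ and $\epsilon>0$, take $a\in M_{r,1}(A)$ from Lemma \ref{lem:column} with $a^*a=1$. The matrix
\[
U=\begin{bmatrix}a&1-aa^*\\0&a^*\end{bmatrix}\in M_{r+1}(A)
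\]
is unitary. Choose a $\lambda$-frame whose range contains all products $U_{ij}^*U_{i'j'}$. Fix $k$, and factor $\psi_k=V^*\pi(\cdot)W$ with $(\pi,H)$ unital and $V,W$ isometries. If $H$ is finite dimensional, $\pi$ itself is multiplicative, so assume it is not. Put $P=VV^*$ and $Q=WW^*$. Both have rank $n_k$.

By \eqref{eq:invertible}, $\|(1-P)\pi(u)Q\|\leq\kappa$ for all unitary matrices $u$ over $\phi(B)$, with $P$ and $Q$ acting diagonally. Apply this to $(U\otimes1_s)^*(m\oplus1_s)(U\otimes1_s)$, where $m\in M_r\otimes M_s$ is unitary, and pass to the first corner. Taking convex combinations, we obtain
\begin{equation}\label{eq:overlap}
|\la(1_H\otimes m)\pi(a)\xi,\pi(a)\eta\ra|\leq\kappa
\end{equation}
for all $s$, all contractions $m\in M_r\otimes M_s$, and all unit vectors $\xi\in QH\otimes\C^s$ and $\eta\in(1-P)H\otimes\C^s$.

Let $\alpha_\xi$ be the density operator on $H$ obtained by restricting the vector state of $\pi(a)\xi\in H\otimes\C^{rs}$ to $B(H)$. Define $\alpha_\eta$ in the same way. We now use the argument of Uhlmann's theorem on purifications. Viewed as operators $\C^{rs}\to H$, the two vectors have polar decompositions $\alpha_\xi^{1/2}v$ and $\alpha_\eta^{1/2}v'$. Right multiplication by $v^*v'$ has the form $1_H\otimes m$ for a contraction $m$. So \eqref{eq:overlap} gives $\Tr(\alpha_\xi^{1/2}\alpha_\eta^{1/2})\leq\kappa$. By the Powers--St{\o}rmer inequality \cite[Section 6.2]{BO},
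\[
\|\alpha_\xi-\alpha_\eta\|_1\geq\|\alpha_\xi^{1/2}-\alpha_\eta^{1/2}\|_2^2\geq2(1-\kappa).
\]
As $s$ varies, the operators $\alpha_\xi$ form a convex set, and so do the $\alpha_\eta$. The Hahn--Banach theorem gives a self-adjoint contraction $T$ with $\Tr(T(\alpha_\xi-\alpha_\eta))\geq2(1-\kappa)$ for all $\xi$ and $\eta$. Take $s=1$. Then for some $\tau\in[-1,1]$, the operator $X=\Phi_a(T)-\tau$ satisfies
\[
QXQ\geq(1-\kappa)Q,\qquad(1-P)X(1-P)\leq-(1-\kappa)(1-P).
\]
By the min-max principle, $X$ has no spectrum in $(\kappa-1,1-\kappa)$, and its positive spectral projection $N$ has rank $n_k$. Thus $N$ is a continuous function of $X$, and the function depends only on $\kappa$. Since $\|X\|\leq2$ and $\|[\pi(x),X]\|\leq\epsilon$ for $x\in F$, the maps $N\pi(\cdot)N$ are asymptotically multiplicative as $F$ increases and $\epsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:values}(3)]
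Suppose $\OL(A)<\gamma$. Compose the maps of Theorem \ref{thm:unital} with the normalized traces. Any weak* cluster point is a tracial state on $A$. So $\OL(A)\geq\gamma$ if $A$ has no tracial state, and part (1) gives equality.
\end{proof}

\subsection{Applications}
\begin{corollary}\label{cor:simple}
Let $A$ be separable, simple and nuclear. Then
\[
\OL(A)=\begin{cases}1&\text{if $A$ is quasidiagonal,}\\
c&\text{if $A$ is not quasidiagonal and not unital,}\\
\gamma&\text{if $A$ is not quasidiagonal and is unital.}\end{cases}
\]
\end{corollary}
\begin{proof}
Such an algebra is strong NF if and only if it is quasidiagonal \cite{BK01}. So the first two cases follow from Theorems \ref{thm:main} and \ref{thm:values}(2). If $A$ is unital and $\OL(A)<\gamma$, the maps of Theorem \ref{thm:unital} induce a unital *-homomorphism into an ultraproduct of matrix algebras. It is isometric by simplicity, so $A$ is quasidiagonal. Theorem \ref{thm:values}(1) completes the third case.
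\end{proof}

\begin{corollary}
If $A$ is nuclear and stable, then $\OL(A)=1$ when $A$ is strong NF, and $\OL(A)=c$ otherwise.
\end{corollary}
\begin{proof}
A stable $C^*$-algebra has no nonzero unital quotient.
\end{proof}

It was asked in \cite[Section 3.3]{Eck09} how $\OL$ behaves under tensoring with the compact operators. By Corollary \ref{cor:simple}, $\OL(\mathcal{O}_2\otimes K(\ell^2))=c$, which differs from both $\OL(\mathcal{O}_2)=\gamma$ and $\OL(K(\ell^2))=1$. In particular, $\OL$ is not a Morita invariant.

The last section of \cite{Eck09} singles out $C[0,1]\otimes\mathcal{B}$ as a test case for Question \ref{q:JOR}, where $\mathcal{B}$ is L.~G.~Brown's primitive quasidiagonal algebra that is not strong NF. As noted there, this tensor product has no separating family of quasidiagonal irreducible representations. Theorem \ref{thm:main} therefore gives $\OL(C[0,1]\otimes\mathcal{B})\geq c$.

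\section{Concluding Remarks}
Both endpoints of $[c,\gamma]$ are values of $\OL$. The interior is not reached by separable simple algebras, by stable algebras, or by unital algebras without tracial states. We have not been able to decide the general case.

\begin{question}
Is there a $C^*$-algebra $A$ with $c<\OL(A)<\gamma$?
\end{question}

The Toeplitz algebra $\mathcal{T}$ is a natural first case. By \cite[Theorem 3.4]{JOR} and Theorem \ref{thm:values}(1), we have $c<\sqrt\gamma\leq\OL(\mathcal{T})\leq\gamma$. Theorem \ref{thm:unital} gives no information here, because $\mathcal{T}$ has characters. What is missing is a version of Proposition \ref{prop:local} for unital algebras that remains valid up to $\gamma$.

\begin{thebibliography}{99}
\bibitem{BK97} B. Blackadar and E. Kirchberg, \emph{Generalized inductive limits of finite-dimensional $C^*$-algebras}, Math. Ann. 307 (1997), 343--380.
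\bibitem{BK01} B. Blackadar and E. Kirchberg, \emph{Inner quasidiagonality and strong NF algebras}, Pacific J. Math. 198 (2001), 307--329.
\bibitem{BK07} B. Blackadar and E. Kirchberg, \emph{Irreducible representations of inner quasidiagonal $C^*$-algebras}, arXiv:0711.4949.
\bibitem{BO} N. P. Brown and N. Ozawa, \emph{$C^*$-algebras and finite-dimensional approximations}, Graduate Studies in Mathematics 88, Amer. Math. Soc., 2008.
\bibitem{CSSWW} E. Christensen, A. M. Sinclair, R. R. Smith, S. A. White and W. Winter, \emph{Perturbations of nuclear $C^*$-algebras}, Acta Math. 208 (2012), 93--150.
\bibitem{Eck08} C. Eckhardt, \emph{On $\OL$ structure of nuclear, quasidiagonal $C^*$-algebras}, arXiv:0809.3227.
\bibitem{Eck09} C. Eckhardt, \emph{Perturbations of completely positive maps and strong NF algebras}, arXiv:0906.3510.
\bibitem{Haagerup} U. Haagerup, \emph{All nuclear $C^*$-algebras are amenable}, Invent. Math. 74 (1983), 305--319.
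\bibitem{HP} F. Hansen and G. K. Pedersen, \emph{Jensen's inequality for operators and L\"owner's theorem}, Math. Ann. 258 (1982), 229--241.
\bibitem{JNRX} M. Junge, N. J. Nielsen, Z.-J. Ruan and Q. Xu, \emph{$\mathcal{COL}_p$ spaces---the local structure of non-commutative $L_p$ spaces}, Adv. Math. 187 (2004), 257--319.
\bibitem{JOR} M. Junge, N. Ozawa and Z.-J. Ruan, \emph{On $\OL$ structures of nuclear $C^*$-algebras}, Math. Ann. 325 (2003), 449--483.
\bibitem{Paulsen} V. Paulsen, \emph{Completely bounded maps and operator algebras}, Cambridge University Press, 2002.
\bibitem{Pedersen} G. K. Pedersen, \emph{$C^*$-algebras and their automorphism groups}, Academic Press, 1979.
\end{thebibliography}

\end{document}
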